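\documentclass{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\graph}{\mathcal{G}}
\newcommand{\cl}[1]{\langle #1\rangle}

\title{Orientation-Constrained Rectangular Layouts\\ in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
Given an $n$-vertex plane graph and a set of forbidden orientations for its edges and junctions, we find a rectangular layout dual to the graph that avoids these orientations, or determine that there is none, in deterministic $O(n)$ time. We also list all such layouts with $O(n)$ delay in $O(n)$ space. These bounds are optimal, and they hold whether or not the corners of the layout are specified. The previous algorithm took quadratic time for each choice of corners. The same method finds a perfect matching in a bipartite planar graph in $O(n)$ time, improving the previous bound of $O(n\log n)$.
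\end{abstract}

\section{Introduction}

A \emph{rectangular layout} divides a rectangle into finitely many rectangles in such a way that no point belongs to four of them. Layouts serve as floorplans for buildings and circuits, and as the stylized maps known as rectangular cartograms~\cite{Raisz}. In these applications one usually starts from the \emph{dual graph}, which records the pairs of rectangles that must touch. The graphs that can be realized are well understood~\cite{KK}, and one realization can be found in linear time~\cite{KH}. That realization may, however, place a western country to the east of its neighbor. It is therefore natural to forbid some orientations of each contact between two rectangles, and some orientations of each junction of three.

Van Kreveld and Speckmann~\cite{KS} handled constraints of this kind by exhaustive search. Eppstein and Mumford~\cite{EM} (see also the journal version~\cite{EMSV}) gave the first polynomial algorithm. When the four corner rectangles are prescribed, they test for a constrained layout in $O(n^2)$ time, and list all constrained layouts in polynomial time per layout. When the corners are not prescribed, they try every choice. Their algorithm builds a partial order that can have quadratically many elements, and they ask whether subquadratic time is possible. We know of no later improvement.

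In this paper we show that $O(n)$ time suffices, with or without prescribed corners. We also list the constrained layouts with $O(n)$ worst-case delay, using $O(n)$ space in total (Theorem~\ref{thm:main}). Our algorithms are deterministic and use ordinary arithmetic on integers of $O(\log n)$ bits. They solve a more general problem, which includes perfect matching in bipartite planar graphs. Miller and Naor~\cite{MN} reduced that problem to planar shortest paths with negative weights, and the best bound we know for it is the $O(n\log n)$ of Karczmarz~\cite{Kar}. We obtain $O(n)$.

As in the work of Propp~\cite{Propp}, Felsner~\cite{Felsner} and Fusy~\cite{Fusy}, the lattice of layouts can be described by integer heights. Orientation constraints then restrict the heights modulo four. Such restrictions are not difference constraints, and keeping one copy of each variable per residue destroys planarity. General negative-weight shortest path algorithms~\cite{BNW} could be applied to the resulting graph, at the price of several logarithmic factors. Instead we follow Fakcharoenphol and Rao~\cite{FR} in summarizing each piece of a separator decomposition by a matrix indexed by its boundary. A piece with $k^2$ vertices has a boundary of size about $k$, so merely writing down these matrices would cost $\Theta(n\log n)$ time. Our main step is to merge the matrices in compressed form, in time $O(k^{1.9})$. The total is then dominated by the smallest pieces, and is linear.

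The compression rests on an observation of Li and Parter~\cite{LP}: by a VC-dimension argument, distances to a short stretch of a face follow only polynomially many patterns. (A tight bound for unweighted undirected graphs appears in~\cite{FMW}.) Patterns have been tabulated to build distance oracles~\cite{FMWN}, and Mozes, Wallheimer and Weimann~\cite{MWW} store them in persistent trees with fingerprints. We show that there are still few patterns in the presence of modular restrictions, and we use them to glue pieces together one stretch of boundary at a time.

\section{Preliminaries}

Throughout, $\graph$ is a connected simple plane graph with $n\ge3$ vertices whose inner faces are triangles; every dual graph of a layout with at least three rectangles has this form. A \emph{dart} is an edge with a direction, and $-d$ is the reverse of the dart $d$. A layout gives the dart from $u$ to $v$ a \emph{label} $0$, $1$, $2$ or $3$ in $\Z_4$, according to whether $v$ touches the right, top, left or bottom side of $u$. We identify layouts that have the same labels.

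An \emph{edge constraint} forbids a label for a dart. Each inner face of $\graph$ corresponds to a T-junction, which has twelve possible orientations: the junction lies in the interior of one of the four sides of one of its three rectangles. A \emph{junction constraint} forbids one of these orientations. Prescribing the corners (giving a \emph{corner assignment}) amounts to saying on which side of the bounding rectangle each wall that reaches it ends. This fixes the labels of the edges on the outer face, so it is a special case of edge constraints.

\subsection{Regular labelings}

We use the following theorem of Kant and He~\cite{KH}. Consider a simple plane graph whose outer face is a 4-cycle, whose inner faces are triangles, and which has no separating triangle. Label the darts of its inner edges so that reversing a dart adds $2$, so that the darts leaving each inner vertex form four nonempty blocks labeled $0,1,2,3$ in counterclockwise order, and so that the darts entering the four outer vertices have labels $0,1,2,3$ respectively. Then a layout with these labels, in which the outer vertices frame the others, exists and can be constructed in linear time.

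We need a version that does not mention corners. An \emph{angle} of $\graph$ is a pair $(d,d')$ of darts with the same tail, where $d'$ follows $d$ counterclockwise. It is \emph{inner} or \emph{outer} according to the face that contains it. A labeling $\lambda$ with $\lambda(-d)=\lambda(d)+2$ is \emph{regular} if the angles have weights
\[
w(d,d')\equiv\lambda(d')-\lambda(d)\pmod 4
\]
that lie in $\{0,1\}$ for inner angles, lie in $\{2,3,4\}$ for outer angles, and sum to $4$ around each vertex. The weights are determined by $\lambda$.

The sum of the weights in a triangle is congruent to $2+2+2$ and at most $3$, so it is $2$. If the outer face has length $b$, then Euler's formula gives $2n-2-b$ triangles. Hence the weights sum to
\begin{equation}\label{eq:sums}
4\text{ at each vertex},\qquad 2\text{ in each triangle},\qquad 2b+4\text{ in the outer face}.
\end{equation}

\begin{lemma}\label{lem:regular}
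The labelings of the layouts of $\graph$ are exactly its regular labelings. A layout can be constructed from its labeling in $O(n)$ time.
\end{lemma}

\begin{proof}
Given a layout, let $w(d,d')$ count the corners of the tail rectangle between the contacts $d$ and $d'$. At an inner angle the two contacts meet in a point, which may or may not be a corner. At an outer angle the rectangle joins and leaves the outer boundary at two different corners. So the labeling is regular.

Conversely, let $\lambda$ be regular. Surround $\graph$ by a 4-cycle of new vertices, one for each label. In each outer angle $(d,d')$ add $w(d,d')-1$ darts, labeled $\lambda(d)+1,\dots,\lambda(d')-1$, leading to the corresponding new vertices. The next outer angle starts with $-d'$, so its first new dart has label $\lambda(d')+3=\lambda(d')-1$. By~\eqref{eq:sums}, the labels of the new darts therefore advance by exactly four as we go around $\graph$. We obtain a plane graph with triangular inner faces whose labels meet the conditions of Kant and He.

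It remains to exclude parallel edges and separating triangles. Give weight $1$ to the new angles at vertices of $\graph$. Give weight $1/2$ to an inner angle at a new vertex if its triangle contains an edge of the outer cycle, and weight $0$ otherwise. Each triangle has total weight $2$ and no angle in it exceeds $1$. A cycle of length $\ell$ with $q$ vertices inside it encloses $2q+\ell-2$ triangles, so the enclosed angles at the vertices of the cycle have total weight
\[
2(2q+\ell-2)-4q=2\ell-4.
\]
Each enclosed triangle with an edge on the cycle contributes at least $1$ to this total. This rules out $\ell=2$, so the graph is simple. If $\ell=3$ and $q>0$, three different triangles contribute, which is again impossible. Now apply the theorem of Kant and He and discard the frame.
\qed
\end{proof}

\section{Constrained layouts as periodic systems}\label{sec:periodic}

\subsection{Periodic systems}

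We begin with a more general problem. Fix constants $p$, $\Delta$ and $W$. A \emph{periodic system} consists of a connected plane graph $N=(V,E)$, with all degrees and face lengths at most $\Delta$, and a nonempty relation $R_{uv}\subset\Z^2$ for each edge $uv$, such that:
\begin{itemize}
\item $R_{uv}$ is closed under coordinatewise minimum and maximum;
\item $R_{uv}+(p,p)=R_{uv}$;
\item there is an integer $c_{uv}$, of polynomial magnitude, with $c_{uv}\le t-s\le c_{uv}+W$ for all $(s,t)\in R_{uv}$.
\end{itemize}
Each relation has a description of constant size. A \emph{solution} is a function $h\colon V\to\Z$ with $(h(u),h(v))\in R_{uv}$ for every edge. Two solutions are \emph{equivalent} if they differ by a constant multiple of $p$. We allow loops and parallel edges. They can be removed by subdividing each edge twice and putting the equality relation on two of its three pieces.

Each relation can be rewritten as a periodic family of \emph{implications}. For each $s\in\Z$, let $(s',t')$ be the least pair in $R_{uv}$ with $s'\ge s$, and write
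\[
h(u)\ge s\ \Rightarrow\ h(u)\ge s',\qquad h(u)\ge s\ \Rightarrow\ h(v)\ge t'.
\]
Do the same with $u$ and $v$ exchanged. Every pair in $R_{uv}$ obeys these implications. Conversely, a pair $(s,t)$ that obeys them is the maximum of two members of $R_{uv}$, the least one with first coordinate at least $s$ and the least one with second coordinate at least $t$. So it belongs to $R_{uv}$.

\subsection{Edge and junction constraints}

\begin{lemma}\label{lem:reduction}
Given $\graph$ and a set of edge and junction constraints, in $O(n)$ time we can either determine that there is no constrained layout, or construct a periodic system with $p=4$ whose equivalence classes of solutions are in bijection with the constrained layouts. A solution can be converted to its layout in $O(n)$ time.
\end{lemma}

\begin{proof}
Let $N$ be the medial graph of $\graph$. It has a vertex for each edge of $\graph$, and an edge directed from $d$ to $d'$ for each angle $(d,d')$. It is 4-regular, and its faces are directed closed walks that correspond to the vertices and faces of $\graph$.

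Choose integers $w_0$ on the angles that have the sums~\eqref{eq:sums}, ignoring the restrictions on their range. The angles are the edges of the connected bipartite graph of incidences between vertices and faces of $\graph$, and the required sums on its two sides have the same total. So $w_0$ can be found on a spanning tree of that graph, working inward from the leaves.

Next choose labels $\lambda_0$ with $\lambda_0(-d)=\lambda_0(d)+2$ and $\lambda_0(d')-\lambda_0(d)\equiv w_0(d,d')$. These conditions form a connected plane graph on the darts. The increments around its faces add up to $4$, to $2+6$, or to $(2b+4)+2b$. All three are multiples of four, so $\lambda_0$ exists and is found by a graph search.

For an integer function $h$ on the edges of $\graph$, put
\[
\lambda_h(d)=\lambda_0(d)+h(d),\qquad w_h(d,d')=w_0(d,d')+h(d')-h(d).
\]
The relation for an angle requires $w_h(d,d')$ to lie in $\{0,1\}$ or $\{2,3,4\}$, as appropriate. Since $w_h$ has the same sums as $w_0$, each solution gives a regular labeling $\lambda_h$.

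Conversely, let $\lambda$ be regular with weights $w$. Then $w-w_0$ sums to zero around every face of $N$, so $w=w_h$ for an $h$ that is unique up to a constant. The difference $\lambda-\lambda_h$ is the same on all darts, so exactly one choice of the constant modulo four gives $\lambda=\lambda_h$.

An edge constraint forbids one residue of $h(d)$ modulo four. We delete the pairs with this residue from the relation of an angle at $d$, which preserves closure under minimum and maximum. A junction constraint forbids the combination $w_h(d,d')=0$, $\lambda_h(d)=j$, for one inner angle and one label $j$. The relation of an inner angle is a chain in $\Z^2$, so it too stays closed when we delete these pairs. If a relation becomes empty there is no layout.

Finally we shorten the faces. Let $e_1,\dots,e_\ell$ be the vertices along a face of $N$. For $i<j$, the difference $h(e_j)-h(e_i)$ is the sum of $w_h-w_0$ over the intervening angles. Around a vertex of $\graph$, every partial sum of $w_h$ lies in $[0,4]$. Around the outer face, every partial sum of $w_h-2$ does. Thus, in every solution, $h(e_j)-h(e_i)$ lies in an interval of length four that we can read off from prefix sums of $w_0$. Add the nested chords $e_ie_{\ell+1-i}$ for $1<i<\ell/2$, with these redundant interval constraints. Now faces have length at most four and vertices have degree at most eight. Lemma~\ref{lem:regular} completes the proof.
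\qed
\end{proof}

\section{Merging pieces in subquadratic time}\label{sec:merge}

Fix a periodic system on a simple graph $N$, drawn on the sphere.

\subsection{Rows and their patterns}

Let $Q$ be a subgraph of $N$, not necessarily connected. A function from the vertices of $Q$ to $\Z\cup\{-\infty\}$ is \emph{admissible} if each edge of $Q$ either satisfies its relation or has the value $-\infty$ at both ends. Admissible functions are closed under minimum, maximum, and adding multiples of $p$. We call $Q$ \emph{feasible} if it has an admissible function that is everywhere finite.

A \emph{terminal} of $Q$ is a dart whose tail is in $Q$ but whose edge is not. The value of a function at a terminal means its value at the tail. Suppose that $Q$ is feasible and that $\sigma$ assigns values in $\Z\cup\{-\infty\}$ to some terminals. The admissible functions that are at least $\sigma$ form a nonempty family closed under minimum. They are bounded below on each component where $\sigma$ has a finite value, so there is a least one, $\cl{\sigma}_Q$. When $\sigma$ assigns an integer $t$ to a single terminal $x$, we write $\cl{x,t}_Q$ and call this function a \emph{row} with \emph{source} $x$. It is finite exactly on the component of $x$, and it is nondecreasing in $t$. Moreover,
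\[
\cl{x,t+p}_Q=\cl{x,t}_Q+p,\qquad \cl{\sigma}_Q=\max_x\,\cl{x,\sigma(x)}_Q,
\]
where terms with $\sigma(x)=-\infty$ are omitted.

We will use the following \emph{locality} property. If $Q\subseteq Q'$ and $h=\cl{\sigma}_{Q'}$, then the restriction of $h$ to $Q$ is $\cl{\tau}_Q$, where $\tau$ lists the values of $h$ at the terminals of $Q$. Indeed, $\cl{\tau}_Q$ is at most $h$ and agrees with it at these terminals. Substituting it into $h$ gives a function that is admissible on $Q'$ and at least $\sigma$, and this cannot be smaller than $h$.

We call $Q$ a \emph{patch} when it comes with a closed disk that meets $N$ exactly in $Q$ and in an initial segment of each terminal, ending on the boundary of the disk. The terminals then have a cyclic order. An \emph{arc} is a sequence of consecutive terminals.

\begin{lemma}\label{lem:cross}
Let $A$, $B$ and $Y$ be disjoint arcs of a feasible patch $Q$. Let $f=\cl{\sigma}_Q$ and $g=\cl{\tau}_Q$, where $\sigma$ is defined on $A$ and $\tau$ on $B$. Then, ignoring ties, the result of comparing $f$ with $g$ changes at most once along $Y$.
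\end{lemma}

\begin{proof}
Let $Z$ be a component of the subgraph of $Q$ induced by the vertices where $f>g$. Replace $f$ by $g$ on $Z$. On an edge $uv$ with $u\in Z$ and $v\notin Z$, the new pair $(g(u),f(v))$ is the minimum of the pairs for $f$ and $g$. So the new function is admissible. By the minimality of $f$, it follows that $Z$ contains the tail of a terminal in $A$. Likewise, each component where $g>f$ contains the tail of a terminal in $B$.

Suppose that $y_1,y_2,y_3$ occur in this order in $Y$, with $f>g$ at $y_1$ and $y_3$ and with $g>f$ at $y_2$. A path on which $g>f$ joins $y_2$ to $B$ and cuts the disk in two. The terminals $y_1$ and $y_3$ are on opposite sides of it, and all of $A$ is on one side. But both $y_1$ and $y_3$ are joined to $A$ by paths on which $f>g$, a contradiction. The opposite pattern is excluded symmetrically.
\qed
\end{proof}

The \emph{pattern} of a row on an arc $I$ is its restriction to $I$, considered up to adding a multiple of $p$. The next proof adapts the argument of Li and Parter~\cite{LP}. It uses Sauer's lemma~\cite{Sauer}: a family of subsets of a $u$-element set that shatters no three elements has $O(u^2)$ members.

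\begin{lemma}\label{lem:patterns}
The rows of a feasible patch have $O(m^4)$ patterns on any arc $I$ of $m$ terminals.
\end{lemma}

\begin{proof}
Sources in $I$ account for at most $pm$ patterns, and components with no terminal in $I$ account for one. Consider a component whose terminals in $I$ are $y_1,\dots,y_j$, in order. It suffices to show that its sources outside $I$ give $O(j^4)$ patterns.

The terminals of the component all lie in its outer face, in the order in which they meet the boundary of the disk. The boundary walk of that face from $y_i$ to $y_{i+1}$ passes no other terminal. It is therefore part of the boundary of a face of $N$, and has at most $\Delta$ edges. Hence $f(y_{i+1})-f(y_i)$ lies in a fixed interval of length $\Delta W$, for every row $f$ with source in this component.

Normalize these rows so that $0\le f(y_1)<p$. Then each $f(y_i)$ lies in a fixed set of $O(j)$ integers. Let $U$ be the set of the $O(j^2)$ resulting pairs $(y_i,s)$. The pattern of $f$ is determined by the subset $\{(y_i,s)\in U: f(y_i)\ge s\}$.

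These subsets shatter no three pairs. If two of the pairs have the same terminal, a subset containing the higher one contains the lower one. Otherwise order the pairs along $I$. If one row $f$ selected only the first and third, and another row $g$ selected only the second, we would have $f>g$, $f<g$, $f>g$ at the three terminals. This is impossible when the sources are equal, since the rows are then comparable. When the sources differ it contradicts Lemma~\ref{lem:cross}. Sauer's lemma gives the bound $O(|U|^2)=O(j^4)$.
\qed
\end{proof}

\subsection{Storing rows}

We store vectors over $\Z\cup\{-\infty\}$, of a common length $L\ge2$ that is a power of two, as binary trees with shared subtrees. This is a simple form of the canonical naming used for dynamic strings~\cite{MSU}.

A vector is represented by its \emph{offset}, which is its largest entry, and by a \emph{name}. The all-$(-\infty)$ vector has a special name, and all finite vectors of length one share a name. Any other vector gets its name from a dictionary. The key consists of the names of its two halves and of their offsets relative to the offset of the whole, and the name points back to this key. By induction, two vectors have the same name exactly when they differ by a finite constant.

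Adding a constant takes $O(1)$ time. The following \emph{basic operations} visit $O(\log L)$ nodes and leave their arguments intact:
\begin{itemize}
\item read or change an entry;
\item \emph{splice} two vectors, taking the entries of one on a given interval and those of the other elsewhere;
\item find the first position, at or after a given one, at which two vectors differ.
\end{itemize}
The dictionary is a balanced search tree. Each merge below starts a dictionary of its own, whose size stays polynomial in $L$, so a basic operation takes $O(\log^2L)$ time.

Suppose that, ignoring ties, the comparison of $f$ and $g$ changes at most once along an interval. Then we can form $\max(f,g)$ on that interval in $O(\log^3L)$ time, as follows. Find the first difference in the interval, and suppose that $f$ is larger there. Consider the positions $i$ such that the first difference at or after $i$ lies in the interval and favors $f$. They form a prefix of the interval, whose end we locate by binary search. The maximum is $f$ on this prefix and $g$ on the rest.

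A \emph{table} of length $L$ for a feasible patch $Q$ assigns its terminals to distinct positions among $1,\dots,L$, consistently with their cyclic order. For each terminal $x$ and each $0\le t<p$, it stores the vector of values of $\cl{x,t}_Q$ at the terminals. Unused positions hold $-\infty$.

\subsection{Adding edges along a short arc}

\begin{lemma}\label{lem:step}
Let $Q$ be a feasible patch with a table of length $L$, and let $I$ consist of at most $2m$ terminals that are consecutive in the table. Let $Q'$ be a patch obtained by adding edges that have both darts in $I$, with its terminals in the inherited order. In time $O((L+m^6)\log^3L)$ we can test whether $Q'$ is feasible and, if so, construct a table for it with the same positions.

Afterwards, given the values of a function $\cl{\sigma}_{Q'}$ at the terminals of $Q'$, we can find its values at the terminals of $Q$ within the same time bound.
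\end{lemma}

\begin{proof}
Call a vector $a$ on $I$ \emph{closed} if it is the restriction of a function admissible on $Q'$. This holds exactly when $a$ obeys the implications of the new edges, together with the implications
\[
a(y)\ge t\ \Rightarrow\ a(y')\ge\cl{y,t}_Q(y')\qquad(y,y'\in I,\ t\in\Z),
\]
since the latter say that $\cl{a}_Q$ restricts to $a$.

Form a digraph on $I\times\{0,\dots,p-1\}$, with an edge of weight $j$ from $(y,t)$ to $(y',t')$ for each implication $a(y)\ge t\Rightarrow a(y')\ge t'+pj$. Compute longest paths by the Floyd--Warshall algorithm in $O(m^3)$ time, stopping if a positive cycle appears. A positive cycle would force any finite closed vector to increase without bound, so in that case $Q'$ is infeasible.

Otherwise every vector $a$ has a least closed vector $\bar a$ above it, computable in $O(m^2)$ time. Namely, $\bar a(y')$ is the largest value of $t'+p(i+j)$ over all $y$ with $a(y)=t+pi$ and all paths of weight $j$ from $(y,t)$ to a node $(y',t')$. Every closed vector above $a$ must be this large, and $\bar a$ is closed because paths can be extended. Taking $a=0$ shows that the components of $Q'$ that meet $I$ are feasible. The others are components of $Q$, so $Q'$ is feasible.

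Now let $x$ be a terminal of $Q'$, let $f=\cl{x,t}_Q$, let $a$ be the restriction of $f$ to $I$, and let $g=\cl{\bar a}_Q$. We claim that
\begin{equation}\label{eq:update}
\cl{x,t}_{Q'}=\max(f,g).
\end{equation}
The right side is admissible on $Q$ and equals $\bar a$ on $I$, so it is admissible on $Q'$; and it is at least $t$ at $x$. Conversely, the left side is at least $f$ and is closed on $I$. It is therefore at least $\bar a$ on $I$, and hence at least $g$. This proves the claim.

Up to a multiple of $p$, the function $g$ depends only on the pattern of $f$ on $I$. We group the $O(L)$ stored rows by pattern: splice each with the all-$(-\infty)$ vector to isolate $I$, and sort the results by name and by offset modulo $p$. By Lemma~\ref{lem:patterns} there are $O(m^4)$ groups.

For one row in each group we compute $\bar a$ and then $g$. Write $I=(y_1,y_2,\dots)$. To the left and to the right of $I$, we obtain $g$ by taking the maximum of the rows $\cl{y_i,\bar a(y_i)}_Q$ one at a time. Each of these maxima is of the kind we can compute, by Lemma~\ref{lem:cross} with $A=(y_1,\dots,y_{i-1})$ and $B=(y_i)$. Within $I$ we write in the entries of $\bar a$, putting $-\infty$ at the darts of the new edges. All groups together take $O(m^6\log^3L)$ time.

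Finally we evaluate~\eqref{eq:update} for each row, using the appropriate shift of the vector $g$ of its group. If $x\in I$, then $g(x)\ge t$, so $g\ge f$ and the answer is $g$. Otherwise the answer is $g$ on $I$, and we treat position $x$ directly. The remaining positions form at most three intervals, to each of which Lemma~\ref{lem:cross} applies with $A=(x)$ and $B=I$. This takes $O(\log^3L)$ time per row.

For the last statement, we keep the vector $\bar a$ of each group, and the group and shift of each row. By locality, $h=\cl{\sigma}_{Q'}$ is the maximum of the rows $\cl{x,h(x)}_{Q'}$ over the terminals $x$ of $Q'$. On $I$, each of these rows is a shift of a stored vector $\bar a$. We find the largest shift that occurs in each group and take the maximum of the resulting $O(m^4)$ vectors, in $O(L+m^5)$ time.
\qed
\end{proof}

\subsection{Merging solid sets}

Call a vertex set $X$ \emph{solid} if both $N[X]$ and $N-X$ are nonempty and connected. In this case $N-X$ lies in a single face of $N[X]$. A thin neighborhood of the complement of that face is a disk that makes $N[X]$ a patch. A single vertex is also a patch.

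\begin{lemma}\label{lem:merge}
Let a solid set $X$ be partitioned into sets $X_1,\dots,X_q$, each solid or a single vertex. Suppose that the patches $N[X_i]$ are feasible and have $K\ge2$ terminals in total, and that we have their tables. Let $L$ be the maximum of $K$ and the lengths of these tables. In time $O(K^{11/6}\log^3L)$ we can test whether $N[X]$ is feasible and, if so, construct a table for it of length less than $2K$.

Afterwards, given the values of a function $\cl{\sigma}_{N[X]}$ at the terminals of $N[X]$, we can find its values at all $K$ terminals within the same time bound.
\end{lemma}

\begin{proof}
Take disjoint disks for the $N[X_i]$, and choose edges that connect the sets $X_i$ into a tree. Join the disks by thin strips that run beside these edges without touching $N$. The result is a single disk, which makes the disjoint union $Q_0$ of the $N[X_i]$ a patch. A tour around the tree gives the order of its terminals in $O(K)$ time.

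Number the terminals in this order, starting from one that leaves $X$. Outside the disk, the edges between different sets $X_i$ are disjoint chords, so their darts are nested like parentheses. No terminal that leaves $X$ lies between the two darts of a chord, because the connected graph $N-X$ joins it to the first terminal. Put $m=\lceil K^{1/6}\rceil$, and cut the positions into blocks of $m$.

We first build a table for $Q_0$. If a block contains $j\ge1$ terminals of $N[X_i]$, they form an arc of $N[X_i]$ and occupy at most two intervals of its old table. Restrict each row of that table to this arc and find the name of the result. By Lemma~\ref{lem:patterns}, only $O(j^4)$ names occur. For each of them, copy the $j$ entries individually to their new positions in a new vector. Then splice the appropriate shift of this vector into each row of the new table that has its source in $X_i$. These rows start out as all-$(-\infty)$. Summed over $i$, this takes $O(K+m^5)$ basic operations and dictionary searches per block.

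Next we scan the blocks from left to right. At each block we add the edges whose later dart lies in it. Suppose that such an edge has its earlier dart before the block. By nesting, every remaining terminal between that dart and the block also has its partner in the block. Thus the block, together with at most $m$ remaining terminals immediately before it, forms a consecutive set $I$ containing all darts of the new edges.

After this addition no terminal remains between the two darts of any added edge. We can therefore enlarge the disk to absorb these edges, obtaining a patch with the inherited order, and Lemma~\ref{lem:step} applies. After the last block we have $N[X]$. The total time is
\[
O\bigl((K/m)(K+m^6)\log^3L\bigr)=O(K^{11/6}\log^3L).
\]
The last statement follows from locality, by applying the last statement of Lemma~\ref{lem:step} to the blocks in reverse order.
\qed
\end{proof}

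\section{Constrained layouts in linear time}

\subsection{A hierarchy of solid sets}

The pieces of a separator decomposition need not be solid: they can be disconnected, and they can surround one another. We repair this by splitting them into components and filling in their holes. In this section $n$ is the number of vertices of $N$, and $\delta(X)$ is the set of edges leaving $X$.

We use Goodrich's theorem~\cite{Goodrich} that the following binary tree can be constructed in $O(n)$ time for any planar graph. Each node $\nu$ represents a set $V_\nu$ of $n_\nu$ vertices, and the root represents $V$. The set $V_\nu$ is partitioned into a separator $S_\nu$ of size $O(\sqrt{n_\nu})$, which is stored at $\nu$, and the sets of the children of $\nu$. Each child has at most $2n_\nu/3$ vertices, and no edge joins the sets of the two children.

Let $E_\nu$ consist of $\delta(V_\nu)$ and the edges that touch $S_\nu$, and put $k_\nu=|E_\nu|$.

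\begin{lemma}\label{lem:sum}
$\sum_\nu k_\nu^{1.9}=O(n)$.
\end{lemma}

\begin{proof}
Every edge of $E_\nu$ touches $S_\mu$ for some ancestor $\mu$ of $\nu$, possibly $\nu$ itself. Let $k_{\nu\mu}$ count the edges of $E_\nu$ that touch $S_\mu$. For fixed $\mu$ there are $O(\sqrt{n_\mu})$ such edges, and each is counted only at the $O(\log 2n_\mu)$ descendants whose sets contain one of its endpoints. So $\sum_\nu k_{\nu\mu}=O(\sqrt{n_\mu}\log 2n_\mu)$.

Sizes grow geometrically toward the root, so the sum of $n_\mu^{-0.01}$ over the ancestors of any node is $O(1)$. Hence $k_\nu=O(\max_\mu n_\mu^{0.01}k_{\nu\mu})$, and
\[
\sum_\nu k_\nu^{1.9}
=O\Bigl(\sum_\mu n_\mu^{0.019}\Bigl(\sum_\nu k_{\nu\mu}\Bigr)^{1.9}\Bigr)
=O\Bigl(\sum_\mu n_\mu^{0.97}\Bigr).
\]
The nodes with $s\le n_\mu<3s/2$ have disjoint sets, so there are at most $n/s$ of them. The last sum is therefore $O(n)$.
\qed
\end{proof}

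\begin{lemma}\label{lem:hierarchy}
Let $z$ be a vertex of degree one in $N$. In $O(n)$ time we can construct a tree of vertex sets whose root is $V\setminus\{z\}$, whose leaves are single vertices, and in which each internal node $X$ is solid and is partitioned by its children $X_i$. The tree comes with the lists $\delta(X)$, and the numbers $K(X)=\sum_i|\delta(X_i)|$ satisfy $\sum_XK(X)^{1.9}=O(n)$.
\end{lemma}

\begin{proof}
The \emph{parts} of a node $\nu$ are the single vertices of $S_\nu$ and the components of the subgraphs induced by the sets of its children. Any two parts, of any nodes, are nested or disjoint. The \emph{atoms} of $\nu$ are its parts and the components of $N-V_\nu$. They partition $V$, and the edges between different atoms are exactly $E_\nu$.

\smallskip\noindent\emph{The sets.}
If $C$ is a part and $Z$ is a component of $N-C$, then $Z$ and its complement are both solid. If $z\notin Z$, we call $Z$ a \emph{hole} of $C$. If $z\in Z$, we call $V\setminus Z$ the \emph{filling} of $C$; it is the union of $C$ and its holes. Note that a solid set that contains $C$ and avoids $z$ also contains the filling of $C$.

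Our tree consists of all holes, all fillings, and all single vertices other than $z$, ordered by inclusion. Its root $V\setminus\{z\}$ is the hole of the part $\{z\}$.

To see that this is a tree, let $Z$ and $Z'$ be components of $N-C$ and $N-C'$. If $C\subseteq C'$, then $Z'$ is connected and avoids $C$, so it is contained in $Z$ or disjoint from $Z$. If $C$ and $C'$ are disjoint, then one of the connected sets $Z$ and $V\setminus Z$ avoids $C'$, so it is contained in $Z'$ or disjoint from $Z'$. In each case the two cuts do not cross, and their sides that avoid $z$ are nested or disjoint.

\smallskip\noindent\emph{The size bound.}
We assign each internal node $X$ to a node $\nu$ in such a way that $X$ is a union of atoms of $\nu$, each contained in a single child of $X$.

Suppose first that $X$ is a filling, and let $C$ be a minimal part with filling $X$. If $C$ is a single vertex, take $\nu$ with $C\subseteq S_\nu$. Otherwise take the deepest $\nu$ for which $C$ is a component of $N[V_\nu]$. In both cases $C$ is a union of atoms. Each atom in $C$ is a single vertex or a smaller part, whose filling is a proper subset of $X$ by minimality. Every other atom that meets $X$ lies in a hole of $C$. So the assignment has the required property.

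Suppose next that $X$ is not a filling. Take a highest node $\nu$ such that $X$ is a hole of a part $C$ of $\nu$. Then $X$ is a union of atoms, and each part inside $X$ has its filling properly inside $X$. Consider a component of $N-V_\nu$ inside $X$. If there is one, then $\nu$ is not the root, and the component $C'$ of $N[V_\nu]$ containing $C$ is a part of the parent of $\nu$. Our component lies in a component of $N-C'$. The latter is contained in $X$, so it is a hole of $C'$, and it differs from $X$ by the choice of $\nu$. Again the property holds.

The sets assigned to $\nu$ are holes or fillings of its parts, or fillings of components of $N[V_\nu]$. Their boundaries thus have total size at most $2k_\nu+k_\nu$. An edge between two children of such a set lies in $E_\nu$, and it determines the set. Hence the numbers $K(X)$ of these sets sum to at most $5k_\nu$, and the bound follows from Lemma~\ref{lem:sum}.

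\smallskip\noindent\emph{The construction.}
Let $M_\nu$ be the multigraph with edge set $E_\nu$ obtained by contracting the atoms of $\nu$. We build these graphs in two passes. Going up the tree, we know the darts that leave the set of each child of $\nu$, grouped by the components of their tails. We add the darts at $S_\nu$. An edge of $E_\nu$ lies within $V_\nu$ exactly when both of its darts are present, so a graph search gives the components of $N[V_\nu]$ and the darts that leave them. Going down the tree, we get the components of $N-V_\nu$ by deleting the parts inside $V_\nu$ from the graph of the parent. Both passes take $O(\sum_\nu k_\nu)=O(n)$ time.

Two edges at a part $C$ lead to the same component of $N-C$ exactly when they belong to the same biconnected component of $M_\nu$. This gives the boundaries of all holes and fillings in linear time. Now let every vertex send one unit of flow to $z$ along a fixed spanning tree of $N$. The net flow across a boundary tells us which side avoids $z$, and how many vertices that side has.

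Bucket sort the sets by size and process them in increasing order. For each dart, maintain the largest processed set that it leaves, initially its tail alone. When we reach $X$, a dart leaving $X$ points either to an earlier copy of $X$, recognized by its size, or to a child of $X$. In the first case we discard $X$. In the second, we find all children by a search that crosses the boundary edges of children that are not in $\delta(X)$; this succeeds because $N[X]$ is connected. The search and the pointer updates take $O(K(X))$ time.
\qed
\end{proof}

\subsection{Finding and listing solutions}

\begin{lemma}\label{lem:solve}
Given a periodic system, a vertex $v_0$ and an integer $t$, in $O(n)$ time we can find the least solution $h$ with $h(v_0)\ge t$, or determine that the system has no solution.
\end{lemma}

\begin{proof}
Attach a new vertex $z$ to $v_0$ by an edge with the equality relation, and build the tree of Lemma~\ref{lem:hierarchy}. Its leaves have tables of constant size. Apply Lemma~\ref{lem:merge} at the internal nodes from the bottom up, stopping if an infeasible set is found.

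The merge at $X$ takes time $O(K(X)^{1.9}+\max_iK(X_i)^{1.9})$, where the maximum is over its internal children. The second term pays for the logarithmic factors when a child has a longer table than $X$. Each set has only one parent, so the total is $O(n)$.

The root has a single terminal $x$, the dart from $v_0$ to $z$, and the solution we want is the row $\cl{x,t}_{N-z}$. The table of the root gives its value at $x$. By locality and the last statement of Lemma~\ref{lem:merge}, a pass down the tree finds its values at all terminals, and so at all vertices, in $O(n)$ time.
\qed
\end{proof}

To list the solutions we use, as in~\cite{EM}, the strongly connected components of a graph of implications. Periodicity lets us avoid building that graph. The traversal is a reverse search~\cite{AF} with alternating output~\cite{Uno}.

\begin{lemma}\label{lem:list}
One solution from each equivalence class of a periodic system can be listed with $O(n)$ delay, using $O(n)$ space and $O(n)$ preprocessing time.
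\end{lemma}

\begin{proof}
Fix $v_0$. For each $t\in\{0,\dots,p-1\}$ we list the solutions with $h(v_0)=t$. Let $h_0$ be the solution given by Lemma~\ref{lem:solve}. We may assume that $h_0(v_0)=t$, as otherwise there is nothing to list.

For each vertex $v$ and each $i\ge1$, let the \emph{item} $(v,i)$ stand for the statement $h(v)\ge h_0(v)+i$. Draw an edge from $(v,i+1)$ to $(v,i)$, and an edge for each implication between items. Every item has $O(1)$ outgoing edges. The solutions we want correspond to the finite sets of items that have no outgoing edge and omit $(v_0,1)$. Call these sets \emph{good}.

The \emph{level} of $(v,i)$ is $\lceil i/p\rceil$. Since $h_0+pj$ is a solution for every $j$, no edge leads to a higher level. Each strongly connected component therefore lies in one level, and all levels are translates of the first. In $O(n)$ time we find the components of the first level, and number them so that edges between them lead to smaller numbers. Order the components of all levels by level and then by number.

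Define the parent of a nonempty good set by deleting its last component. This gives a finite tree on the good sets, rooted at the empty set. We store a good set $D$ as its solution $h$. Its last component contains one of the items $(v,h(v)-h_0(v))$, so the parent can be found in $O(n)$ time.

A child of $D$ adds a component that comes after every component of $D$, omits $(v_0,1)$, and has all its outgoing edges ending in $D$. Such a component contains one of the $n$ items $(v,h(v)-h_0(v)+1)$. Among the components that contain these items, no two are translates of each other. Otherwise the lower one would contain an item of $D$, and so would lie wholly in $D$. These components thus have at most $pn$ items in total, and we can test them all in $O(n)$ time.

We can therefore move to the parent, the first child or the next sibling in $O(n)$ time, and traverse the tree without a stack. Output the nodes of even depth when they are first entered, and those of odd depth when they are last left. Only a constant number of moves separate consecutive outputs.
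\qed
\end{proof}

Combining Lemmas~\ref{lem:reduction}, \ref{lem:solve} and~\ref{lem:list} gives our main result.

\begin{theorem}\label{thm:main}
Let $\graph$ be a plane graph with $n$ vertices, given with any set of edge and junction constraints, and with or without a corner assignment. In deterministic $O(n)$ time we can construct a layout of $\graph$ that obeys the constraints, or determine that none exists. All such layouts can be listed with $O(n)$ delay, using $O(n)$ space and $O(n)$ preprocessing time.
\end{theorem}

The first bound is the time needed to read the input, and the delay is the time needed to write a layout. The worst-case delay cannot be improved even if we report only the labels that change. For example, a path has four layouts, and any two of them differ on every edge.

\section{Finding perfect matchings}

The reduction of Miller and Naor~\cite{MN} can be made to produce a periodic system with $p=1$.

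\begin{theorem}\label{thm:matching}
In deterministic $O(n)$ time we can find a perfect matching in an $n$-vertex bipartite planar graph, or determine that there is none.
\end{theorem}

\begin{proof}
Embed the graph and treat each component $H$ separately. We may assume that the two color classes of $H$ have equal size. Using a spanning tree, find integers $w_0$ on the edges that sum to $1$ at every vertex. Direct all edges from one color class to the other. Any other integer weighting with these sums differs from $w_0$ by a circulation, so it has the form
\[
w(e)=w_0(e)+h(\text{face left of }e)-h(\text{face right of }e)
\]
for an integer function $h$ on the faces. Conversely, every $h$ gives such a weighting. The perfect matchings are the weightings with all values in $\{0,1\}$, a condition that puts an interval relation on each edge of the dual of $H$.

Replace each dual vertex of degree greater than three by a tree of degree-three vertices joined by equality relations. Each face of the resulting graph surrounds a vertex of $H$. In a perfect matching, any run of consecutive edges at that vertex has total weight $0$ or $1$. So the difference of $h$ between any two corners of the face lies in a known interval of length one. Adding nested chords as in Lemma~\ref{lem:reduction} gives a periodic system of linear size, and Lemma~\ref{lem:solve} applies.
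\qed
\end{proof}

\section{Conclusions and open problems}

We have shown that orientation constraints add only a constant factor to the cost of constructing a rectangular layout, which answers the question of Eppstein and Mumford about subquadratic time. We have not tried to make this factor small, and a simpler linear-time algorithm would be welcome. Our methods do not address their questions about sliceable and area-universal layouts.

The listing bound is optimal for explicit output, but a layout could also be described implicitly, by the components added to or removed from the previous one. Brenner and Fink recently showed how to list the lower sets of any partial order in constant amortized time (see the account in~\cite{CHMV}). Can $k$ constrained layouts be listed implicitly in $O(n+k)$ time, without first constructing the partial order?

Finally, Lemma~\ref{lem:patterns} depends on neighboring heights being confined to a bounded range. It would be interesting to know how far this assumption can be relaxed, and in particular whether negative cycles in planar digraphs with arbitrary weights can be detected in linear time.

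\end{document}
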